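# Global regularity of radial compressible Navier–Stokes flows in two dimensions with constant viscosities and large adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\gamma_0$ such that, for every $\gamma\ge\gamma_0$, radially symmetric strong solutions of the isentropic Navier–Stokes equations in a disc exist for all time. The viscosities are arbitrary constants, the data are arbitrarily large, and the domain contains the origin. The main step is a decay estimate for the energy near the origin, uniform as the viscosity tends to zero.

## 1. Introduction

In the disc $\{|x|<R\}\subset\mathbb R^2$ consider
$$\rho_t+\operatorname{div}(\rho\mathbf u)=0,\qquad(\rho\mathbf u)_t+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla\rho^\gamma=\mu\Delta\mathbf u+(\mu+\lambda)\nabla\operatorname{div}\mathbf u,\tag{1.1}$$
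with $\mathbf u=0$ on the boundary. Here $\mu>0$ and $\lambda\ge-\mu$ are constants. Put $\nu=2\mu+\lambda$.

**Known results.** With constant viscosities, global regularity in two dimensions is known for small energy (Li–Xin [1]). It is also known when $\nu$ exceeds a threshold depending on the data (Danchin–Mucha [2], Lei–Xiong [3]).

Results with no such restriction use density-dependent viscosities. For $\lambda=\rho^\beta$, the range $\beta>3$ of Vaigant–Kazhikhov [4] was improved to $\beta>4/3$ [5], to $\beta>1$ [6] and to $\beta=1$ [7]. For symmetric flows with degenerate viscosities, see [8].

With constant viscosities the problem has been open even for radial flows, once the domain contains the origin (see [9]). Global radial weak solutions exist (Jiang–Zhang [10]), and Huang–Matsumura [11] characterized breakdown by the behaviour of the density at the centre. In three dimensions, radial solutions do implode for some $\gamma$ (Merle–Raphaël–Rodnianski–Szeftel [12]).

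**New results.** We solve the two-dimensional radial problem for all large $\gamma$.

**Theorem 1.** *There is an absolute constant $\gamma_0$ with the following property. Let $\gamma\ge\gamma_0$, and let $R,\mu,\lambda$ be arbitrary. Let $\rho_0=\rho_0(|x|)\in W^{1,q}$ with $2<q<\infty$ and $\inf\rho_0>0$. Let $\mathbf u_0=u_0(|x|)x/|x|\in H^2\cap H^1_0$. Then (1.1) has a unique global strong solution. For every $T<\infty$,*
$$\rho\in C([0,T];W^{1,q}),\quad\mathbf u\in C([0,T];H^2)\cap L^2(0,T;W^{2,q}),\quad\mathbf u_t\in L^2(0,T;H^1),$$
*and $\rho$ is bounded above and away from zero on $[0,T]$.*

**Theorem 2.** *In the same setting, let $m=\int_0^r\rho\,r'dr'$ and $\kappa=\frac13\gamma^{-0.96}$. For $t\ge t_\circ>0$ and $0<r\le R$,*
$$\int_0^r\Big(\rho u^2+\frac{\rho^\gamma}{\gamma-1}\Big)r'dr'\le C_*m^\kappa+C\gamma^{-4}\nu^{2-2/\gamma}m^{1/\gamma}.$$
*Here $C$ is absolute. The constant $C_*$ depends only on $\gamma,R,t_\circ$, the total mass, and upper bounds for $\nu$, the initial energy and $\nu\|\operatorname{div}\mathbf u_0\|_{L^1}$.*

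The constant $\gamma_0$ is large and we do not compute it. The exponents of ordinary gases, swirl and nonradial flows are not covered. The problem is nevertheless energy-supercritical for every $\gamma$: the scale-invariant size of the energy in the innermost mass $m$ is $m^{1/\gamma}$. Theorem 2 crosses this threshold because $\kappa>1/\gamma$.

**Method.** Without viscosity, incoming waves amplify no faster than $r^{-\alpha}$, with $\alpha=1-c/\sqrt\gamma$. Focusing a fixed amount of energy would require the rate $r^{-1}$. Viscosity destroys the maximum principle behind this bound. We recover it approximately on time intervals with little dissipation, and we find such an interval by pigeonholing. A bilinear estimate lets us localize in the mass variable.

We borrow the following ideas:

- the weak entropies of Lions–Perthame–Tadmor [13], applied to Navier–Stokes flows by Chen–Perepelitsa [14];
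- radius-dependent invariant regions, from Tsuge [15];
- bilinear interaction identities, as in Tartar and Golse–Perthame [16];
- the effective flux and pressure estimates of Hoff and Lions [17].

The only result used without proof is the local theory with its continuation criterion (Sun–Zhang [18]). *In a smooth bounded planar domain with no-slip boundary condition, data with the regularity and positivity in Theorem 1 have a unique strong solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\rho$ is unbounded on $[0,T^*)$.*

By uniqueness this solution is radial. Its density stays positive because $\operatorname{div}\mathbf u\in L^1_{\rm loc}([0,T^*);L^\infty)$. We work with this solution throughout.

## 2. Notation and the iteration

We write $X\lesssim Y$ if $X\le CY$ with $C$ absolute, and $X\approx Y$ if also $Y\lesssim X$. The exponent $\gamma$ is always large. The symbol $o(1)$ denotes a quantity tending to $0$ as $\gamma\to\infty$, uniformly in everything else.

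Put $dx=r\,dr$ and $dm=\rho\,dx$. We use $(m,t)$ as coordinates, and a dot denotes $\partial_t$ at fixed $m$. With
$$P=\rho^\gamma,\qquad D=u_r+u/r,\qquad\pi=P-\nu D,\qquad|\nabla u|^2=u_r^2+u^2/r^2,$$
the equations give
$$\dot r=u,\quad\dot\rho=-\rho D,\quad\dot u=-r\pi_m,\quad\dot\pi=\nu\rho(r^2\pi_m)_m+\nu|\nabla u|^2-\gamma PD.$$

Let $\theta=(\gamma-1)/2$ and $\sigma(p)=\sqrt\gamma\,\theta^{-1}p^{\theta/\gamma}$, so that $p\approx\gamma p^{1/\gamma}\sigma(p)^2$. Define $p_L$ by $\sigma(p_L)=L$. Set
$$\sigma=\sigma(P),\quad U=|u|+\sigma,\quad S=\max(\sigma,\sigma(|\pi|)),\quad V=|u|+S,\quad\hat\rho=\max(P,|\pi|)^{1/\gamma}.$$
The energy per unit mass is $\approx U^2$. Let $\mathcal E=\{P/2\le\pi\le2P\}$. Then
$$|\sigma^2-\sigma(p)^2|\lesssim\frac{\nu|D|}{\gamma\hat\rho}\ \text{ for }p=\pi_+,\,|\pi|;\qquad\nu|D|\approx P+|\pi|\approx\gamma\hat\rho S^2\ \text{ off }\mathcal E.\tag{2.1}$$

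Let $w(z)=\min(1,z^2)$. Let $f_L$ be the even convex function with $f_L(0)=0$ and $f_L'(p)=w(\sigma(p)/L)$ for $p\ge0$. Then
$$f_L(p)\approx|p|\,w(\sigma(|p|)/L),\qquad f_L''(p)\approx\gamma^{-1}L^{-2}|p|^{-1/\gamma}1_{|p|<p_L}.$$
For $f=f_L$, the equation for $\pi$ yields
$$\partial_t\frac{f(\pi)-f(P)}\rho+\partial_m\big(\nu rf'(\pi)\dot u\big)+\nu f''(\pi)\dot u^2=\frac\Sigma\rho,\tag{2.2}$$
where
$$\Sigma=D(f(\pi)-f(P))+\nu|\nabla u|^2f'(\pi)+\gamma PD(f'(P)-f'(\pi)).$$
Considering $\mathcal E$ and its complement separately gives $|\Sigma|\lesssim\gamma\nu|\nabla u|^2w(S/L)$. We use (2.2) only as an inequality "$\le$", which is justified by smoothing $f$ and Fatou's lemma.

For a box $B=[0,M]\times I$ in the $(m,t)$ plane, define
$$N_L(B)=\frac\nu\gamma\iint_Bf_L''(\pi)\dot u^2\,dm\,dt,$$
$$\mathcal Q_a(B)=\sup_{t\in I}\int_{m\le M}\Big(\rho U^2w(U/a)+\frac{f_a(\pi)}\gamma\Big)dx+\iint_B\nu|\nabla u|^2w(V/a)\,dx\,dt+\sup_{L\ge a}N_L(B).$$
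This quantity is nonincreasing in $a$. Fix $t_0<T^*$ and put
$$\Lambda=e^{(\log\gamma)^2},\qquad\Gamma=e^{\gamma^{0.96}},\qquad\tau(a,Q)=\frac1{\Lambda a}\min\Big\{r\Big(\frac Q{\Lambda a^2},t_0\Big),\frac Q{\nu a}\Big\}.$$
Let $B(a,Q)=[0,Q/a^2]\times[t_0-\tau(a,Q),t_0]$. Note that $\Lambda$ dominates every fixed power of $\gamma$.

**Proposition 3.** *Suppose that $B(a,Q)$ lies in the domain of the solution, $\mathcal Q_a(B(a,Q))\le Q$, and $\nu^2\le\gamma^4Qa^{1/\theta}$. Then $\mathcal Q_{\Gamma a}(B(\Gamma a,Q))\le Q/2$.*

**Proof of Theorem 2 for $t<T^*$, assuming Proposition 3.** Integrate (2.2) over the disc. There is no boundary term, since $\dot u=0$ on the wall. With the energy identity, this gives $\mathcal Q_a(B)\le Q_0$ for all $a$ and $B$. Here $Q_0$ depends only on the initial energy and $\nu\|\operatorname{div}\mathbf u_0\|_{L^1}$.

Since $\tau(a,Q)\le R/a$, we can choose $a_0$ so that the hypotheses hold for $(a_0,Q_0)$ and every $t_0\in[t_\circ,T^*)$. Put
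$$a_k=\Gamma^ka_0,\qquad Q_k=\max\big(2^{-k}Q_0,\ \gamma^{-4}\nu^2a_k^{-1/\theta}\big).$$
Since $\Gamma^{1/\theta}\le2$, we have $Q_k/2\le Q_{k+1}\le Q_k$. The box $B(a,Q)$ increases with $Q$, so by induction the hypotheses hold for every $(a_k,Q_k)$.

Let $Q_{k+1}a_{k+1}^{-2}\le m\le Q_ka_k^{-2}$. At time $t_0$,
$$\int_0^mU^2dm\le ma_k^2+Q_k\le2Q_k.$$
The lower bound on $m$ gives
$$2^{-k-1}\le(ma_0^2/Q_0)^\kappa,\qquad a_{k+1}^{-1/\theta}\le(\gamma^4m/\nu^2)^{1/\gamma}.$$
These imply the stated estimate. For $m\ge Q_0a_0^{-2}$, use the energy identity. ∎

Sections 3–6 prove Proposition 3.

## 3. Rescaling and the stress estimate

Assume the hypotheses of Proposition 3, and shift $t_0$ to $0$. For $A\ge\Lambda^{10}a$, the *frame at level $A$* measures velocity, density, mass, length and time in the respective units
$$A,\qquad A^{1/\theta},\qquad Q/A^2,\qquad\ell=(QA^{-2-1/\theta})^{1/2},\qquad\ell/A.$$
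The equations keep their form, with viscosity $\nu(QA^{1/\theta})^{-1/2}$. The unit of energy is $Q$ in every frame. Thus in each frame
$$\nu\le\gamma^2,\qquad\mathcal Q_\varepsilon([0,\Lambda^{20}]\times[-\tau,0])\le1,\tag{3.1}$$
where
$$\varepsilon=\Lambda^{-10},\qquad m_*=1/\Lambda,\qquad r_*=\min\{r(m_*,0),1/\nu\},\qquad\tau=r_*/\Lambda.$$
In Sections 3–5 we work in one frame, and all points lie in the box of (3.1). Write $d(B)=\iint_B\nu|\nabla u|^2w(V/\varepsilon)\,dx\,dt$.

**Lemma 4.**

(a) *For $L\ge\varepsilon$ and at each time, $\{S\ge L\}$ has volume $\lesssim\gamma/p_L$ and mass $\lesssim L^{-2}$.*

(b) *$\int_{\rho\ge2}\rho\,dm\lesssim\gamma2^{-\gamma}$. In particular, $m\lesssim r^2+\gamma2^{-\gamma}$.*

(c) *$r_*\gtrsim\sqrt{m_*}$ and $\nu\tau\le m_*$. Also $r(2m_*,t)\ge r_*/2$ and $r(m_*/2,t)\le r(m_*,0)+r_*$.*

(d) *$\nu\int\sup_m(u^21_{|u|\ge1})\,dt\lesssim1$.*

(e) *Let $\hat f_L=f_L(\min(|\pi|,p_L))$. For $L\ge\varepsilon$ and $m_*/4\le M\le\Lambda^5$,*
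$$\nu\int\sup_{m\le3M}r^2\hat f_L\,dt\lesssim\gamma M.$$

*Proof.* (a) We have $P\,dx\approx\gamma\sigma^2dm$, and $f_\varepsilon(\pi)\approx|\pi|$ where $|\pi|\ge p_L$. This bounds the volume, and also the mass of $\{P\ge p_L\}$. On the rest of the set, $\rho\le p_L^{1/\gamma}$.

(b) If $\rho\ge2$, then $\rho\lesssim\gamma2^{-\gamma}\sigma^2$.

(c) The first two bounds follow from (b) and the definitions. Since $\int_0^{2m_*}|u|\,dm\lesssim\sqrt{m_*}$, the means of $r$ over $[m_*/2,m_*]$ and $[m_*,2m_*]$ move by $\lesssim\Lambda^{1/2}\tau=o(1)r_*$. Now use that $r$ increases with $m$.

(d) Integrate $\partial_r(|u|-\frac12)_+^2$ from the origin.

(e) By (3.1), some point of $(r/2,r)$ has $\hat f_L\lesssim\gamma/r^2$. Moreover $|r\partial_m\hat f_L^{1/2}|^2\lesssim f_L''(\pi)\dot u^2$. Hence $r^2\hat f_L\lesssim\gamma+M\int f_L''(\pi)\dot u^2dm$. Integrate in time. ∎

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_M(m)=\chi(m/M)$, and define
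$$F_L(t)=\frac1\gamma\int\chi_1\,(f_L(\pi)-f_L(P))\,dx,\qquad d'(t)=\int_{m\le2}\nu|\nabla u|^2w(V/\varepsilon)\,dx.$$

**Lemma 5.** *For $L\ge\Lambda^4$ and $s\le t$,*
$$F_L(t)+N_L([0,1]\times[s,t])\le F_L(s)+C\int_s^t\!\!\int_{m\le2}\nu|\nabla u|^2w(V/L)\,dx\,dt+\frac CL,\tag{3.2}$$
$$|F_L(t)|\lesssim\frac1L+\Big(\frac{\nu d'(t)}{\gamma p_L}\Big)^{1/2}.\tag{3.3}$$
*In particular, there is $s\in[-\tau,-\tau/2]$ with $|F_L(s)|\lesssim1/\Lambda$ for all $L\ge\Lambda^4$.*

*Proof.* Multiply (2.2) by $\chi_1/\gamma$. For (3.2) we must bound
$$\frac\nu\gamma\iint_{m\le2}r|f_L'(\pi)\dot u|\,dm\,dt.$$
Split the domain into $\{\sigma(|\pi|)\le K\}$ with $K=\varepsilon$, and $\{K/2<\sigma(|\pi|)\le K\}$ with $K=2\varepsilon,4\varepsilon,\dots$. On each piece,
$$|f_L'|\lesssim w(K/L)(f_K''\hat f_K)^{1/2}.$$
By Cauchy–Schwarz and Lemma 4(a),(e), the piece contributes $\lesssim w(K/L)\min(1,1/K)$. The sum is $\lesssim1/L$.

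For (3.3), the set $\{S\le\varepsilon\}$ contributes $\lesssim(\varepsilon/L)^2$ by (3.1). Elsewhere use $|f_L(\pi)-f_L(P)|\le w(S/L)\nu|D|$ and Cauchy–Schwarz. Lemma 4(a) gives $\int_{S\ge\varepsilon}w(S/L)^2dx\lesssim\gamma/p_L$.

For the last assertion choose $s$ with $d'(s)\le2/\tau\lesssim\Lambda^{3/2}$. ∎

## 4. Entropies

For $j=0,1$, let $\omega_j$ be the probability measure on $[-1,1]$ with density proportional to $(1-z^2)^{j-\frac12+\frac1{2\theta}}$. The density of $\omega_1$ is at most $\frac34\sqrt{1-z^2}$. An interval of length $l$ has $\omega_0$-measure $\lesssim l^{1/2}$.

For a function $g(\xi)$ and $p\in\mathbb R$, put
$$\langle g\rangle_p=\int g(u+\sigma_pz)\,d\omega_0,\qquad[g]_p=\int g(u+\sigma_pz)\,d\omega_1.$$
We take $\sigma_p=\sigma(p_+)$, except in Step 4 of Section 6, where $\sigma_p=\sigma(|p|)$. The present section holds for both choices. Integration by parts in $z$ gives
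$$\theta p^{1/\gamma}\langle(\xi-u)g\rangle_p=p[g']_p\quad(p>0),\qquad\partial_p(p[g]_p)=\langle g\rangle_p.\tag{4.1}$$

For $\psi(m,r,\xi)$, primes denote $\xi$-derivatives and $\psi_m,\psi_r$ denote partial derivatives. Put $q_\psi=\pi[\psi']_\pi$. Using (4.1), $\dot\sigma=-\theta\sigma D$, $r_m=1/(\rho r)$ and $\rho ru_m=D-u/r$, we obtain
$$\partial_t\langle\psi\rangle_P+\partial_m(rq_\psi)=(\mathcal V_\psi+\mathcal G_\psi)/\rho.\tag{4.2}$$
The viscous production is
$$\mathcal V_\psi=\mathcal C_\psi-D\int_\pi^P\langle\psi''\rangle_p\,dp,\qquad\mathcal C_\psi=\rho\dot u\,(\langle\psi'\rangle_P-\langle\psi'\rangle_\pi),$$
and the geometric production is
$$\mathcal G_\psi=\rho u\langle\psi_r\rangle_P+\pi\Big[\psi_r'+\rho r\psi_m'+\frac{\psi'-u\psi''}r\Big]_\pi.$$
The second term of $\mathcal V_\psi$ is $-\nu D^2$ times an average of $\psi''$. For $E=\xi^2/2$ we have $\mathcal C_E=\mathcal G_E=0$. The reflection $\check\psi(\xi)=\psi(-\xi)$ satisfies
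$$\mathcal G_{\check\psi}(u)=-\mathcal G_\psi(-u)\quad\text{at fixed }m,r,P,\pi.\tag{4.3}$$

Say that $\psi$ has *range* $(L_-,L_+)$, where $\varepsilon\le L_-\le L_+$, if $\psi''$ is independent of $\xi$ for $|\xi|\le L_-$ and
$$|\psi''-k|+|\xi\psi'''|\lesssim\min(1,L_+/|\xi|)^{1/2}\quad\text{for some }k(m,r)=O(1).$$

**Lemma 6.** *Let $\psi$ have range $(L_-,L_+)$, and put $\varpi(V)=1_{V\ge L_-}\min(1,L_+/V)^{1/4}$. Then*
$$|\mathcal C_\psi|\lesssim\varpi(V)\frac{\rho|\dot u|\,\nu|D|}{\gamma\hat\rho V}.\tag{4.4}$$
*For any weight $\varpi$ supported in $[L_-,\infty)$, the bound (4.4) implies*
$$\iint_B|\mathcal C_\psi|\,dx\,dt\lesssim\Big(n_\varpi\,d(B)\sup_{L\ge L_-}N_L(B)\Big)^{1/2},\tag{4.5}$$
*where $n_\varpi$ is the sum of $\sup\varpi^2$ over dyadic intervals. For the weight above, $n_\varpi\lesssim\log(2L_+/L_-)$.*

*Proof.* If $V<L_-$, then $\mathcal C_\psi=0$. With $v=|u|+\varsigma$,
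$$\Big|\partial_\varsigma\int\psi'(u+\varsigma z)\,d\omega_0\Big|=\Big|\int z\,(\psi''-k)\,d\omega_0\Big|\lesssim\min(1,L_+/v)^{1/4}\frac\varsigma v.$$
For $\varsigma\le|u|/2$ this follows from the bound on $\psi'''$. Otherwise it follows from the bounds on $\psi''-k$ and $\omega_0$.

Integrate in $\varsigma$ between $\sigma_\pi$ and $\sigma$. Off $\mathcal E$, enlarge the interval to $[0,S]$. Then (2.1) gives (4.4).

On $\{L/2<V\le L\}$ we have $\nu(\rho\dot u/\gamma\hat\rho V)^2\lesssim\frac\nu\gamma\rho f_L''(\pi)\dot u^2$. Cauchy–Schwarz gives (4.5). ∎

Multiplying (4.2) by $\chi_M$ produces the flux
$$\mathcal F=\int_s^t\!\!\int\chi_M'\,rq_\psi\,dm\,dt.$$
Put $r_1=10\sqrt{m_*}$. We use two cutoffs, with the following parameters.

| | $M$ | $\varrho$ | $L_0$ | $\iota$ |
|---|---|---|---|---|
| $\chi_{\rm out}$ | $\Lambda^5$ | $r_*/4$ | $1/\Lambda$ | $0$ |
| $\chi_{\rm in}$ | $m_*/4$ | $\varrho_{\rm in}=c\sqrt{m_*}$ | $\Lambda^4$ | $1$ |

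For a small absolute $c$, Lemma 4 gives $r\ge2\varrho$ on $\{m\ge M/2\}$ in both cases. Define
$$\mathcal H=\iint_{m\le3M,\ r\ge\varrho}\Big\{\Big(\frac{|\pi|}r+\iota\frac{\rho|\pi|}{r_1}\Big)1_{V\ge L_0/16}+\frac{\varrho\rho U^2}{r^2}1_{U\ge L_0/16}\Big\}dx\,dt.$$

**Lemma 7.** *Let $\psi\ge0$ vanish for $|\xi|\le L_0$. Suppose that, for $M/2\le m\le3M$,*
$$|\partial_\xi^j\psi|\lesssim|\xi|^{2-j}\ \ (j\le3),\qquad|\partial_\xi^j\psi_r|\lesssim\frac\varrho{r^2}|\xi|^{2-j},\quad|\partial_\xi^j\psi_m|\lesssim\frac\iota{rr_1}|\xi|^{2-j}\ \ (j\le1).$$
*Then*
$$|\mathcal F|\lesssim\frac{1+L_0\mathcal H}{L_0^2M}+\frac1{L_0\sqrt M}.\tag{4.6}$$
*For the outer cutoff, $|\mathcal F|\lesssim1/\Lambda$.*

*Proof.* Use a smooth dyadic partition in $\xi$. It suffices to prove (4.6), with $L$ in place of $L_0$, for a piece $b\ge0$ supported in $[L,4L]$, where $L\ge L_0/2$. Negative $\xi$ is symmetric.

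*A modified mass coordinate.* Choose smooth nonnegative bumps $\varphi_0,\varphi_1$ at scale $L$. Let $\varphi_0$ equal $1$ on $|\xi|\le L/8$ and vanish for $|\xi|\ge L/4$. Let $\varphi_1\not\equiv0$ be supported in $[L/2,3L/4]$. Take $\varphi=\varphi_0$ or $\varphi=\varphi_0-K\varphi_1$, with $K$ a large absolute constant. Set
$$\phi=(1-\chi(r/\varrho))(\varphi-1),\qquad\tilde m=m+\int_0^m\langle\phi\rangle_P\,dm'.$$
Then $|\tilde m-m|\lesssim L^{-2}\ll M$. Where $r\ge2\varrho$, (4.2) gives
$$\tilde m_m=\langle\varphi\rangle_P,\qquad\partial_t\tilde m=-rq_\varphi+\int_{m'\le m}(\mathcal V_\phi+\mathcal G_\phi)\,dx.$$

For $g=L^2\phi$ on $m\le3M$, and for $g=b$ on $M/2\le m\le3M$,
$$\iint(|\mathcal V_g|+|\mathcal G_g|)\,dx\,dt\lesssim1+L\mathcal H.$$
This follows from Lemma 6 and from $|u|\,[|g''|]_\pi\lesssim L$, which holds because $\omega_1$ has bounded density.

Multiply (4.2) for $b$ by $\chi_M(m)-\chi_M(\tilde m)$ and integrate. We find
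$$\mathcal F=\iint\chi_M'(\tilde m)\,r\,\Theta(\varphi)\,dm\,dt+O\Big(\frac{1+L\mathcal H}{L^2M}\Big),\tag{4.7}$$
where $\Theta(\varphi)=\langle\varphi\rangle_Pq_b-\langle b\rangle_Pq_\varphi$.

*The sign of $\Theta$.* The supports of $\varphi$ and $b$ are separated, so $\Theta=0$ unless $S\ge L/8$. Put
$$\mathfrak e=\Big(\frac LS\Big)^{1/2}\frac{|\pi|\,\nu|D|}{\gamma\hat\rho L}1_{S\ge L/8}.$$
Off $\mathcal E$, (2.1) gives $|\Theta|\lesssim|\pi|L\,1_{S\ge L/8}\lesssim\mathfrak e$.

On $\mathcal E$, first replace $P$ by $\pi$ in $\Theta(\varphi_j)$. By (4.1) the result is $\theta\pi^{1/\gamma}$ times the double average of $(\xi-\xi')b(\xi)\varphi_j(\xi')$. It is therefore comparable to
$$I_j=\theta\rho L\langle\varphi_j\rangle_\pi\langle b\rangle_\pi.$$
To estimate the replacement error, let $g$ be $\varphi_j$ or $b/L^2$, and let $\Delta=|\sigma-\sigma_\pi|$. Since $g\ge0$ and $|g''|\lesssim L^{-2}$, we have $|g'|\lesssim\sqrt g/L$. Hence
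$$|\langle g\rangle_P-\langle g\rangle_\pi|\lesssim\langle g\rangle_\pi^{1/2}\frac\Delta L+\frac{\Delta^2}{L^2}.$$
Also $|q_g|\lesssim\theta\rho S\langle g\rangle_\pi$ and $\langle g\rangle_\pi\lesssim(L/S)^{1/2}$. By Young's inequality, the error is at most a small multiple of $I_j$ plus
$$C\theta\rho(L/S)^{1/2}S^2\Delta^2/L\lesssim\mathfrak e.$$
Thus $cI_j-C\mathfrak e\le\Theta(\varphi_j)\le CI_j+C\mathfrak e$.

If $I_0\ne0$, then $[u-\sigma_\pi,u+\sigma_\pi]\supset[L/4,L]$. The exponent of $\omega_0$ lies in $(-\frac12,0]$, so in that case $\langle\varphi_0\rangle_\pi\lesssim\langle\varphi_1\rangle_\pi$. For $K$ large we conclude that
$$\Theta(\varphi_0)\ge-C\mathfrak e,\qquad\Theta(\varphi_0-K\varphi_1)\le C\mathfrak e.$$
The two choices of $\varphi$ in (4.7) therefore bound $\mathcal F$ from above and below, up to $CM^{-1}\iint_{m\le3M}r\mathfrak e\,dm\,dt$.

On $\{L'/2<S\le L'\}$ we have $\pi^2\lesssim p_{L'}\hat f_{L'}$. Lemma 4(a),(e) then give $\nu\iint r^2\pi^2dx\,dt\lesssim\gamma^2M$ on this set. Apply Cauchy–Schwarz and sum over dyadic $L'\gtrsim L$. The remaining error is $\lesssim1/(L\sqrt M)$, which proves (4.6).

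*The outer cutoff.* The kinetic term and the set $\mathcal E$ contribute $\lesssim\gamma\tau/r_*$ to $\mathcal H$. Off $\mathcal E$, either $|u|\gtrsim1/\Lambda$ or $S\gtrsim1/\Lambda$. In the first case $|\pi|/r\lesssim\Lambda\nu|\nabla u|^2$. In the second, (2.1) and Lemma 4(c) give $|\pi|/r\lesssim\gamma\Lambda^{5/2}\nu D^2$. So $\mathcal H\lesssim\gamma\Lambda^{5/2}$, and (4.6) gives $|\mathcal F|\lesssim1/\Lambda$. ∎

## 5. The geometric production

Let $O_c(\xi)=\frac12(\xi-c)_+^2$, and define
$$\Psi_c=\int_1^2O_{yc}\,dy,\qquad\Psi^\sharp_c=\frac12\int_1^\infty O_{yc}\,y^{-3/2}dy,$$
$$\beta(m,r)=\max\Big(1,\frac{r_1}r\Big)+\frac{r_1}r\Big(2-\min\Big(1,\frac m{2m_*}\Big)\Big).$$
Let $\alpha=1-c_0/\sqrt\gamma$, with $c_0>0$ a small absolute constant, and let $b=\Lambda^4\beta^\alpha$. For $L\ge2$ put
$$\psi^0_L=\Psi_1-\Psi_L,\qquad\psi_L=\Psi_{\min(\beta,L)}-\Psi_L,\qquad\psi^\sharp_L=\Psi^\sharp_{\min(b,L)}-\Psi^\sharp_L.$$
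These functions are convex and nondecreasing in $\xi$. The first two have range $(1,2L)$. The third, used for $L\ge\Lambda^4$, has range $(\Lambda^4,L)$.

Errors will be measured by
$$\mathcal R=\nu|D||u|\Big(\frac1r1_{V\ge1}+\frac\rho{r_1}1_{|u|\ge1,\ m\le2m_*}\Big).$$
By Cauchy–Schwarz and Lemma 4(b),(d),
$$\iint_B\mathcal R\,dx\,dt\lesssim d(B)^{1/2}.\tag{5.1}$$

On $\mathcal E$, averages without a subscript are taken at $p=\pi$. For any real $c\le L$,
$$[(\xi-u)1_{c<\xi<L}]\ge-\tfrac34(L-c)[1_{\xi>L}].\tag{5.2}$$
Indeed, if $u\ge L$, then $[1_{\xi>L}]\ge\frac12$, while $|\xi-u|$ times the density of $\xi$ is at most $\frac38$. If $u<L$, symmetry cancels all negative contributions except those with $L-u<u-\xi<u-c$. The density decreases with $|\xi-u|$, so the mean of $u-\xi$ on that set is at most $(L-c)/2$. The set has measure at most $[1_{\xi>L}]$.

**Lemma 8.**

(a) *For $m\le2m_*$, both $\mathcal G_{\psi_L}$ and $\mathcal G_{\psi^\sharp_L}$ are at least $-C\mathcal R$.*

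(b) *For all $m$, both $\mathcal G_{\psi^0_L}$ and $\mathcal G_{\psi_L}$ are at least $-C\mathcal R-Cr^{-1}P1_{U\ge1/2}$.*

(c) *There is an absolute $C_1$ with the following property. Let $L\ge C_1$, $m\le2m_*$, $r\ge\varrho_{\rm in}$, $u\ge0$ and $U\ge C_1L$. Then*
$$\mathcal G_{\psi_L}+C\mathcal R\gtrsim\Big(\frac{LP}r+\frac{\rho P}{r_1}\Big)1_{\mathcal E}+\frac{r_1\rho U^2}{r^2}1_{\mathcal E\cup\{u\ge\sigma\}}.$$

*Proof.* **Off $\mathcal E$.** For each of the three functions, $\psi_r$, $\psi'$, $\psi_r'$ and $\psi_m'$ are nonnegative. So for $\pi\ge0$ the pressure term of $\mathcal G_\psi$ is at least $-C\pi|u|r^{-1}1_{V\ge1}\ge-C\mathcal R$. For $\pi<0$ it is evaluated at $\xi=u$ and is $O(\mathcal R)$.

The transport term $\rho u\langle\psi_r\rangle_P$ is nonnegative for $u\ge0$, and gives the gain in (c) when $u\ge\sigma$. For $u<0$ it vanishes unless $|u|<\sigma$. In that case it is $O(\rho\sigma^2|u|r^{-1}1_{V\ge1})=O(\mathcal R)$.

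**On $\mathcal E$.** By (2.1), replacing $\langle\psi_r\rangle_P$ by $\langle\psi_r\rangle_\pi$ costs $O(\mathcal R)$. Each $\psi$ is an average of functions $O_c-O_{L'}$ with $1\le c(m,r)\le L'=yL$. Put
$$\alpha_1=-r\partial_r\log c\in[0,1],\qquad\alpha_2=-\rho r^2\partial_m\log c\ge0.$$
The contribution of $O_c-O_{L'}$ to $r\mathcal G_\psi$ is $X+\pi Y$, where
$$X=\alpha_1c\rho u\langle(\xi-c)_+\rangle+(\alpha_1+\alpha_2-1)c\pi[1_{\xi>c}],$$
$$Y=[(\xi-u)1_{c<\xi<L'}]+L'[1_{\xi>L'}].$$
By (5.2), $Y\ge\frac14L'[1_{\xi>L'}]$. By (4.1),
$$X\ge\alpha_1c\rho\langle\xi(\xi-c)_+\rangle-\Big(1-\alpha_1+\frac{2\alpha_1}\theta\Big)c\pi[1_{\xi>c}]\ge-c\pi[1_{\xi>c}].\tag{5.3}$$
This proves (b) for $\psi_L^0$, and for $\psi_L$ when $r\ge r_1$.

If $u\le0$, then $Y\ge c[1_{\xi>c}]$, so $X+\pi Y\ge0$. From now on let $u\ge0$. We claim that
$$X\ge\tfrac12\alpha_1c\rho u\langle(\xi-c)_+\rangle+\tfrac12(\alpha_2-2)_+c\pi[1_{\xi>c}]\tag{5.4}$$
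for $\psi_L$ when $r\le r_1$, and for both $\psi_L$ and $\psi_L^\sharp$ when $r\ge r_1$ and $m\le2m_*$.

The claim is clear if $\alpha_1=1$ or $\alpha_2\ge2$. In the remaining case $r\ge r_1$, $\alpha_1\ge r_1/(6r)$ and $8\rho r/r_1\le\alpha_2<2$. Hence
$$\theta\sigma_\pi\le2\sqrt\gamma\,\Big(\frac{r_1}{4r}\Big)^\theta=o(1)\alpha_1.$$
So $X=0$ unless $u\ge\frac12$. Also (4.1) gives $\pi[1_{\xi>c}]\le2\theta\sigma_\pi\rho\langle(\xi-c)_+\rangle$. This proves (5.4).

In the region of (c) we have $\beta\approx1$, $\alpha_1\approx r_1/r$, $\alpha_2\approx\rho r/r_1$ and $[1_{\xi>L'}]\gtrsim1$. Thus (5.4) and the bound on $Y$ prove (c).

It remains to treat $\psi_L^\sharp$ with $r\le r_1$, $b<L$ and $u\ge0$. Here $\alpha_1=\alpha$. Put
$$k_b=(\sqrt{b\xi}-b)1_{\xi>b},\qquad K_b=\int_0^\xi k_b,\qquad M_b=[(\xi-u)(\Psi_b^\sharp)''].$$
Averaging (5.3) in $y$ gives
$$r\mathcal G_{\psi^\sharp_L}+Cr\mathcal R\ge\alpha\rho\langle\xi K_b\rangle-\Big(1-\alpha+\frac2\theta\Big)\pi[k_b]+\pi\bar Y,\tag{5.5}$$
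where $\bar Y=M_b-M_L+[k_L]\ge\frac14[k_L]$.

If $\sigma_\pi\ge4L$, then $[k_L]\gtrsim[k_b]$, and the right side of (5.5) is nonnegative.

If $\sigma_\pi\le4L$, then $M_L\le4[k_L]$, and so $\bar Y\gtrsim M_b$. Integration by parts gives
$$M_b\approx\sigma_\pi^2\int(1-z^2)(\Psi_b^\sharp)'''\,d\omega_1,\qquad(\Psi_b^\sharp)'''=\tfrac12b^{1/2}\xi^{-3/2}1_{\xi>b}.$$
Concavity of $k_b$ on $[b,\infty)$ gives $K_b\ge\frac12(\xi-b)k_b$. Therefore $k_b^2\lesssim\xi K_b(\Psi_b^\sharp)'''$. Since $d\omega_1\approx(1-z^2)d\omega_0$ and $\pi\approx\gamma\rho\sigma_\pi^2$, Cauchy–Schwarz yields
$$\pi[k_b]\lesssim\sqrt\gamma\,(\pi M_b)^{1/2}\big(\rho\langle\xi K_b\rangle\big)^{1/2}.$$
For $c_0$ small, the right side of (5.5) is again nonnegative. ∎

**Lemma 9.** *For $L\ge C_1$,*
$$\iint_{\mathcal E\cap\{m\le2m_*,\ r\ge\varrho_{\rm in},\ U\ge C_1L\}}\frac Pr\,dx\,dt\lesssim\frac{\sqrt{\log L}}L.\tag{5.6}$$
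*Moreover, in Lemma 7 we have $|\mathcal F|\lesssim1/\Lambda$ for the inner cutoff as well.*

*Proof.* Integrate (4.2) for $\psi_L$ and $-\check\psi_L$ against $\chi_{\rm out}$. By (3.1) and Lemmas 6 and 7, the integrals of $\chi_{\rm out}\mathcal G$ are $\lesssim\sqrt{\log L}$.

The negative parts of $\mathcal G$ integrate to $\lesssim1+\gamma\tau/r_*\lesssim1$, by Lemma 8(a),(b), Lemma 4(c) and (5.1). So the gain in Lemma 8(c), and its reflection for $u\le0$, integrate to $\lesssim\sqrt{\log L}$. This proves (5.6).

Taking $L=C_1$ bounds the part of the inner $\mathcal H$ on $\mathcal E$. It also bounds the kinetic term on $\{|u|\ge S\}$. Off $\mathcal E$ with $|u|\ge S$, the other terms are $O(\mathcal R)$. Off $\mathcal E$ with $|u|\le S$, (2.1) bounds the whole integrand by
$$C\Lambda^{1/2}(1+\rho)\nu|D|\,1_{S\ge\Lambda^4/32}\lesssim\nu D^21_{V\ge1}.$$
Hence $\mathcal H\lesssim1$, and (4.6) applies. ∎

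**Lemma 10.** $\displaystyle\frac1\tau\int_{-\tau}^0\int_0^{m_*/2}U^21_{U\ge\Lambda^3}\,dm\,dt=o(1)$.

*Proof.* Off $\mathcal E$ with $|u|\le\sigma$, (2.1) gives $\rho U^21_{U\ge\Lambda^3}\lesssim\nu\Lambda^{-6}\,\nu D^2$. Since $\tau\gtrsim\Lambda^{-3/2}$, these points contribute $o(1)$. It remains to treat $\mathcal E\cup\{|u|\ge\sigma\}$.

Let $W=\min(1,r/(2r_*))$, $L=\Lambda^2$ and $\psi=\psi_L^0$. Then
$$\mathcal G_{W\psi}=W\mathcal G_\psi+W_r\big(\rho u\langle\psi\rangle_P+\pi[\psi']_\pi\big).$$
Argue as in Lemma 8. Up to $O(r\mathcal R)$, the last bracket is at least $\rho\langle\xi\psi\rangle_\pi$ on $\mathcal E$, and at least $\rho u_+\langle\psi\rangle_P$ off $\mathcal E$. These lower bounds are nonnegative. They are $\gtrsim L\rho U^2$ at the remaining points with $u\ge0$ and $U\ge\Lambda^3$.

Integrate (4.2) for $W\psi$ and $-W\check\psi$ against $\chi_{\rm out}$. Use Lemma 8(b) and $W/r\le1/r_*$. Over the remaining points with $r\le2r_*$, we get
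$$\frac L{r_*}\iint U^21_{U\ge\Lambda^3}\,dm\,dt\lesssim\sqrt{\log\Lambda}.$$
This contributes $o(1)$ to the average. If $r_*=r(m_*,0)$, Lemma 4(c) shows that no points are left.

Otherwise $r_*=1/\nu$ and $\tau=1/(\nu\Lambda)$. The set $\{U\ge\Lambda^3\}$ has mass at most $\Lambda^{-6}$. By Lemma 4(d), the points with $|u|\ge\sigma$ therefore contribute $\lesssim\Lambda^{-6}/(\nu\tau)=o(1)$.

The other points lie in $\mathcal E$ and have $r\ge1/\nu$ and $\sigma_\pi\ge\Lambda^3/4$. By Lemma 4(e), they occur only on a set of times of measure $\lesssim\nu\Lambda^{-7}=o(1)\tau$. Now use (3.1). ∎

## 6. Proof of Proposition 3

### Step 1. A time interval with little dissipation

Put
$$\eta=\gamma^{-0.45},\qquad J=\Lambda^{10/(1-\alpha)},\qquad A_i=\Lambda^{10}(\Lambda^{20}J)^ia\quad(0\le i\le\lceil1/\eta\rceil).$$
Since $\log J\lesssim\sqrt\gamma\log^2\gamma$, every $A_i$ is at most $\Gamma a$.

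The intervals $I_i=[-\tau(A_i,Q),-\tau(A_{i+1},Q)]$ do not overlap. The nonnegative functions $f_{A_i}-f_{A_{i+1}}$ sum to at most $f_a$. Hence, for some $i$,
$$\int_{I_i}\int_{m\le Q/a^2}\nu|\nabla u|^2w(V/a)\,dx\,dt+\frac1\gamma\int_{m\le Q/a^2}(f_{A_i}-f_{A_{i+1}})(P)\,dx\Big|_{t=0}\lesssim\eta Q.\tag{6.1}$$
Call the frames at levels $A_i$, $JA_i$ and $\Lambda^{10}JA_i$ frames 1, 2 and 3. Let $\tau_1,\tau_2,\tau_3$ be the lengths of their time windows, expressed in whichever frame is in use. Then $\tau_3\ll\tau_2\ll\tau_1$ and $[-\tau_1,-\tau_3/2]\subset I_i$.

We claim that in frame 1, for all $L\ge\Lambda^4$,
$$N_L([0,1]\times[-\tau_1/2,-\tau_3])\lesssim\eta^{1/4}.\tag{6.2}$$
Choose $t\in[-\tau_3,-\tau_3/2]$ with $d'(t)\lesssim\eta/\tau_3$. By Lemma 5 and (6.1), it suffices to show $-F_L(t)\lesssim\eta^{1/4}$.

Define $K$ by $\gamma p_K\tau_3=\nu\eta^{1/2}$. Lemma 4(b) gives $\tau_3\gtrsim\Lambda^{-3/2}(\Lambda^{10}J)^{-2}$, so $K\le\Lambda^{20}J$. For $L\ge K$, (3.3) gives $|F_L(t)|\lesssim\eta^{1/4}$.

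For $L<K$ we have $-F_L\le|F_K|+Z$, where
$$Z=\frac1\gamma\int\chi_1(f_L-f_K)(P)\,dx.$$
By (6.1), $Z(0)\lesssim\eta$. The continuity equation gives
$$|\dot Z|\lesssim\int_{m\le2}|D|\min(P,p_K)\,w(\sigma/L)\,dx\lesssim(\gamma p_Kd'/\nu)^{1/2}.$$
Thus $Z(t)\lesssim\eta+(\gamma p_K\tau_3/\nu)^{1/2}\lesssim\eta^{1/4}$, which proves (6.2).

### Step 2. The incoming energy becomes small

Work in frame 1, with $\psi=\check\psi^\sharp_L$ and $L=\Lambda^5J$. By Lemma 10, $\int\chi_{\rm in}\langle\psi\rangle_Pdm=o(1)$ at some time in $[-\tau_1/2,-\tau_1/4]$. Integrate (4.2) against $\chi_{\rm in}$ from that time.

Lemma 8(a) and (4.3) give $\mathcal G_\psi\le C\mathcal R$, and the integral of $\mathcal R$ is $\lesssim\eta^{1/2}$. The flux is $o(1)$ by Lemma 9. By convexity, $\mathcal V_\psi\le\mathcal C_\psi$. By Lemma 6, (6.1) and (6.2),
$$\iint|\mathcal C_\psi|\,dx\,dt\lesssim\big(\sqrt\gamma\log^2\gamma\cdot\eta^{5/4}\big)^{1/2}=\gamma^{-1/32}\log\gamma=o(1).$$
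Therefore $\int\chi_{\rm in}\langle\psi\rangle_Pdm=o(1)$ throughout $[-\tau_1/4,-\tau_3]$.

Let $g=\check\Psi_J-\check\Psi_{\Lambda^4J}$. Where $b\le J/4$, comparison of second derivatives gives $g\le2\psi$. Where $b>J/4$, we have $r\lesssim\Lambda^5J^{-1/\alpha}$. Since $\langle g\rangle_P\lesssim\Lambda^4JU1_{U\ge J}$, Lemma 4(b) and Cauchy–Schwarz bound the contribution of this region by $C\Lambda^9J^{1-1/\alpha}\lesssim1/\Lambda$.

Rewritten in frame 2, this gives
$$\int\chi_{\rm out}\langle\check\psi^0_{\Lambda^4}\rangle_P\,dm=o(1)\qquad\text{for }-\tau_2\le t\le-\tau_3.\tag{6.3}$$

### Step 3. All energy at high speeds is small at time $-\tau_3$

Let $\zeta=\chi(4r/r_*)$. By Lemma 4(c), $m\le2m_*$ on its support. Suppose that $g|_{\xi=0}=0$ and $|g'|\lesssim1$ where $\zeta_r\ne0$. The term of $\mathcal G_{\zeta^2g}$ containing $\zeta_r$ is then at most
$$\tfrac12\nu D^2\zeta^2+C\Big(\frac{\rho U^2+P}{r_*}+\frac\nu{r_*^2}\Big)1_{r\le r_*/2}.\tag{6.4}$$
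In any frame, the second term of (6.4) has space-time integral $\lesssim\gamma/\Lambda$.

Work in frame 2 with $L=\Lambda^4$. Put $g=E-\check\Psi_1-\Psi_{\min(\beta,L)}$ and
$$\psi=\chi_{\rm out}\check\psi_L^0+\zeta^2g+\chi_{\rm in}(\Psi_L+\check\Psi_L).$$
The three terms are convex and nonnegative, and $\psi$ has range $(1,2L)$.

At some time in $[-\tau_2,-\tau_2/2]$ we have $\int\langle\psi\rangle_Pdm=o(1)$. For the first term this is (6.3), and for the third it is Lemma 10. For the second, use $g\lesssim\min(\beta,L)|\xi|$ and Cauchy–Schwarz, noting that Lemma 4(b) gives
$$\int_0^{2m_*}\min(\beta,L)^2dm\lesssim m_*\log\Lambda.$$

Integrate (4.2) from that time to $-\tau_3$. The fluxes through both mass cutoffs are $o(1)$. So is $\iint|\mathcal C_\psi|$, by (6.1) and (6.2). On $\{V\le1\}$ we have $\mathcal V_\psi=-\nu D^2\zeta^2$, which absorbs the first term of (6.4). On $\{V\ge1\}$ that term integrates to $O(\eta)$.

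What remains of $\mathcal G_\psi$ is $\chi_{\rm out}$ times a convex combination of the productions of four functions:

| function | weight |
|---|---|
| $G_1=E-\psi_L$ | $\zeta^2\chi_{\rm in}$ |
| $G_2=E-\Psi_{\min(\beta,L)}-\check\Psi_L$ | $\zeta^2(1-\chi_{\rm in})$ |
| $G_3=\check\Psi_1+\Psi_L$ | $(1-\zeta^2)\chi_{\rm in}$ |
| $G_4=\check\psi_L^0$ | $(1-\zeta^2)(1-\chi_{\rm in})$ |

Off $\mathcal E$, each production is at most $C\mathcal R$. This follows as in Lemma 8, using also $|[\Psi_L'+\check\Psi_L']_\pi|\le|u|$. That bound holds because $\Psi_L'+\check\Psi_L'$ is odd and $1$-Lipschitz.

On $\mathcal E$ we argue as follows, up to $O(\mathcal R)$.

For $G_1$, the production is nonpositive by Lemma 8(a).

The functions $G_3$ and $G_4$ occur only where $r\ge r_*/4$. Their productions are $\lesssim r_*^{-1}P1_{U\ge1/2}$, whose integral is $\lesssim\gamma/\Lambda$. For $G_4$ this is Lemma 8(b). For $G_3$ it follows from (5.2), since $r\mathcal G_{G_3}$ is the average over $y\in[1,2]$ of
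$$\pi\big(y[1_{\xi<-y}]-[(\xi-u)1_{-y<\xi<yL}]-yL[1_{\xi>yL}]\big).$$

The function $G_2$ occurs only where $m_*/4\le m\le2m_*$. There $r\ge\varrho_{\rm in}$ and $\beta\lesssim1$. With $c=y\beta$ and $L'=yL$, the quantity $-r\mathcal G_{G_2}$ is the average of $X+\pi\tilde Y$, where
$$\tilde Y=[(u-\xi)1_{-L'<\xi<c}]+L'[1_{\xi<-L'}]=[(\xi-u)1_{\xi>c}]+[(\xi-u+L')1_{\xi<-L'}].$$
The reflection of (5.2) gives $\tilde Y\ge0$. There are three cases.

- If $u\ge0$, then $X\ge0$ by (5.4).
- If $u\le0$ and $\sigma_\pi\le L$, then $\tilde Y\ge c[1_{\xi>c}]$. So $X+\pi\tilde Y\ge0$ by (5.3).
- If $\sigma_\pi\ge L$, then (5.3) gives $\mathcal G_{G_2}\lesssim P/r$. This integrates to $o(1)$ by (5.6), applied with $L/(2C_1)$.

Hence $\int\langle\psi\rangle_Pdm=o(1)$ at time $-\tau_3$. Since $\langle\Psi_L+\check\Psi_L\rangle_P\gtrsim U^21_{U\ge4L}$, we obtain, in frame 3,
$$\int\chi_{\rm out}U^21_{U\ge1/\Lambda}\,dm=o(1)\qquad\text{at }t=-\tau_3.\tag{6.5}$$

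### Step 4. The smallness persists up to time $0$

Work in frame 3, so that $\tau=\tau_3$, and use the convention $\sigma_p=\sigma(|p|)$. Let $n=\lfloor\log_2\Lambda\rfloor$ and
$$\Phi_j=\Psi_{2^{-j}}+\check\Psi_{2^{-j}},\qquad\Phi=\frac1n\sum_{j=1}^n\Phi_j,\qquad\psi=\chi_{\rm out}\Phi+\zeta^2(E-\Phi).$$
We have $0\le E-\Phi\le|\xi|$. With (6.5), this gives $\int\langle\psi\rangle_Pdm=o(1)$ at $t=-\tau$.

Averaging (4.4) over $j$ gives a weight $\varpi\lesssim n^{-1}1_{V\ge1/\Lambda}\min(1,1/V)^{1/4}$, for which $n_\varpi\lesssim1/n$. By (4.5) and (3.1), $\iint|\mathcal C_\psi|\lesssim n^{-1/2}$.

Let $v=|u|+\sigma_\pi$. The function $(E-\Phi_j)'$ is odd, and its derivative is bounded and supported in $|\xi|\le2^{1-j}$. Since $\omega_1$ has bounded density,
$$|[\Phi_j'-u\Phi_j'']_\pi|\lesssim|u|\,\frac{2^{-j}}v\,1_{v\ge2^{-j}}.$$
The average over $j$ is $\lesssim\min(1,|u|/n)1_{V\ge1/\Lambda}$. Therefore
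$$(1-\zeta^2)|\mathcal G_\Phi|\lesssim\frac P{r_*}1_{U\ge1/(2\Lambda)}+\frac1n\nu|\nabla u|^21_{V\ge1/\Lambda},$$
and the right side integrates to $o(1)$. The cutoffs are handled by Lemma 7 and (6.4).

The average of $\langle\Phi''\rangle_p$ for $p$ between $\pi$ and $P$ is $\gtrsim1$ when $|u|\ge1$ or $S\ge C$. This is where the convention $\sigma_p=\sigma(|p|)$ is used. Thus (4.2) gives
$$\sup_t\int_0^2U^21_{U\ge2}\,dm+\int_{-\tau}^0\!\int_{m\le2}\nu D^2\big(\zeta^2+1_{|u|\ge1}+1_{S\ge C}\big)dx\,dt=o(1).\tag{6.6}$$

We now show that $\mathcal Q_{\Lambda^4}([0,1]\times[-\tau/2,0])=o(1)$. By (6.6) and (3.1),
$$\sup_t\int_0^2U^2w(U/\Lambda^4)\,dm=o(1).\tag{6.7}$$

Next consider $\iint_{m\le2}\nu|\nabla u|^2w(V/\Lambda^4)\,dx\,dt$. The set $\{V\le\Lambda^2\}$ contributes at most $\Lambda^{-4}$, by (3.1). On its complement $D^2$ is controlled by (6.6), so only $u^2/r^2$ remains. We split into three regions.

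- For $r\le r_*/4$, use (6.6) and $\int_0^{r}D^2dx=\int_0^{r}|\nabla u|^2dx+u(r)^2$.
- For $|u|\ge2$, let $g=(|u|-1)_+\operatorname{sgn}u$. Then $\int_0^rDg\,dr'\ge\int_0^rug\,dr'/r'$. Cauchy–Schwarz gives $\int_{m\le2}ug\,r^{-2}dx\le\int_{m\le2}D^21_{|u|\ge1}dx$, and (6.6) applies.
- The remaining points have $r\ge r_*/4$, $|u|\le2$ and $S\ge\Lambda^2/2$. By Lemma 4(a),(c), they contribute $\lesssim\nu\tau\Lambda^{-4}r_*^{-2}=o(1)$.

So the dissipation term is $o(1)$.

Finally, apply (3.2) for every $L\ge\Lambda^4$, starting at the time $s$ given by Lemma 5. By (6.7), $\gamma^{-1}\int\chi_1f_L(P)\,dx=o(1)$. Hence $N_L$ and $\gamma^{-1}\int f_L(\pi)\,dx$ are $o(1)$ on $[0,1]\times[-\tau/2,0]$, uniformly in $L$.

This box contains $B(\Gamma a,Q)$. The level $\Lambda^4$ of frame 3 is at most $\Gamma a$ in the original units. For $\gamma$ large, Proposition 3 follows. ∎

## 7. Proof of Theorem 1

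Suppose that $T^*<\infty$. We show that $\rho$ is bounded on $[T^*/2,T^*)$, contradicting the continuation criterion. Constants $C_*$ may now depend on the solution, but not on $t$.

Rescale space and time so that $\nu=1$. Put $\delta=\gamma^{-4}$ and $h=2/(\gamma+1)$. Since $\kappa>1/\gamma$, Theorem 2 gives $\int_0^mU^2dm\lesssim\delta m^{1/\gamma}$ for all small $m$. Jensen's inequality gives
$$m\,(2m/r^2)^{\gamma-1}\le\int_0^rP\,dx.$$
With the energy bound, this shows that $m\to0$ uniformly in $t$ as $r\to0$. Combining the two estimates, we find $r_0\in(0,R)$ such that
$$m\lesssim r^{2-h},\qquad\int_0^mU^2dm\lesssim\delta r^h\qquad\text{for }r\le r_0.\tag{7.1}$$

**A weighted energy estimate.** Let $W=\min(r,r_0/2)^{-2h}$ and $\vartheta=\chi(2r/r_0)$. Define
$$E_W=\int\Big(\frac{\rho u^2}2+\frac P{\gamma-1}\Big)W\,dx,\qquad X_W=\int|\nabla u|^2W\,dx,\qquad Y_W=\int\vartheta P^2W\,dx.$$
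Since $W$ is nonincreasing, $X_W\le\int D^2W\,dx$. Let $\ell_j=2^{-j}r_0$, and let $u_j=\max|u|$ on $[\ell_{j+1},\ell_j]$. Then $\sum u_j^2\ell_j^{-2h}\lesssim X_W$. By (7.1), $\int_{r\le\ell_j}|u|\,dm\lesssim\sqrt\delta\,\ell_j$. The energy equation therefore gives
$$\dot E_W+X_W\le\int W_ru\Big(\frac{\rho u^2}2+\frac P{\gamma-1}+\pi\Big)dx\lesssim hX_W+h\sqrt{X_WY_W}.\tag{7.2}$$

To control $Y_W$, put
$$Z(r)=\int_0^rPWr'\,dx',\qquad\varphi=\frac{\vartheta Z}{r^2},\qquad I=\int u\varphi\,dm.$$
Then
$$\dot I=\int\pi\Big\{\vartheta\Big(PW-\frac Z{r^3}\Big)+\frac{\vartheta_rZ}{r^2}\Big\}dx+\int u\dot\varphi\,dm.$$
By Minkowski's inequality,
$$\Big(\int\frac{\vartheta Z^2}{Wr^6}dx\Big)^{1/2}\le\sqrt{Y_W}\int_0^1y^{1-h}dy\le\tfrac23\sqrt{Y_W}.$$
Since $\pi=P-D$, the first integral in $\dot I$ is at least
$$\tfrac13Y_W-C\sqrt{X_WY_W}-C_*(1+\|D\|_{L^2}).$$

For $r\le r_0$ we have $Z\lesssim\gamma\delta r^{1-h}$ and $|\dot Z|\lesssim\gamma\int_0^rP|\nabla u|Wr'dx'$. Also $\int_{r\ge r'}\vartheta|u|r^{-2}dm\lesssim\sqrt\delta\,\vartheta(r')/r'$. Dyadic summation and Fubini's theorem give
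$$\Big|\int u\dot\varphi\,dm\Big|\lesssim\gamma\delta X_W+\gamma\sqrt\delta\sqrt{X_WY_W},\qquad|I|\lesssim\gamma\sqrt\delta\,E_W=\frac{E_W}\gamma.$$
Combine these bounds with (7.2). For a small absolute $c>0$ and large $\gamma$,
$$\frac d{dt}(E_W-cI)+\tfrac12X_W\le C_*(1+\|D\|_{L^2}).$$
Hence $E_W$ is bounded and $X_W$ is integrable on $[T^*/2,T^*)$.

**The density bound.** Let $\bar m$ be the total mass. The equations give
$$\partial_t\log\rho=\pi-P\le\pi|_{r=R}+\frac d{dt}\int_m^{\bar m}\frac ur\,dm'+\int_0^{\bar m}\frac{u^2}{r^2}\,dm'.\tag{7.3}$$
The time integral of $\pi|_{r=R}$ is bounded, because
$$R^2\pi|_{r=R}=\int u^2dm+2\int P\,dx-\frac d{dt}\int ru\,dm.$$
By (7.1),
$$\int\frac{|u|}r\,dm\le C_*+C\sqrt{E_W}\sum_j\ell_j^{h/2}\le C_*,$$
$$\int\frac{u^2}{r^2}\,dm\le C_*+C\sum_ju_j^2\ell_j^{-h}\le C_*(1+X_W).$$
Integrating (7.3) in time shows that $\rho$ is bounded on $[T^*/2,T^*)$. This contradiction proves $T^*=\infty$, and completes the proofs of Theorems 1 and 2. ∎
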